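\documentclass[letterpaper,12pt]{amsart}

\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\n}{\nabla}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\Av}{\mathcal A}

\begin{document}

\title[The form spectrum of contractible manifolds]{The spectrum of the Laplacian on forms over contractible manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We construct complete metrics of bounded geometry on $\R^n$, $n\geq7$, whose Hodge Laplacian is invertible on forms of every degree. They come from a uniformly contractible $3$-dimensional complex of bounded valence with the same property. Thus the zero-in-the-spectrum question has a negative answer for contractible manifolds, and also for uniformly contractible complexes and manifolds with boundary.

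The same method gives complete uniformly contractible manifolds of bounded geometry, without boundary, which are not hyperspherical. This answers a question of Gromov.
\end{abstract}

\maketitle

\section{Introduction}

Let $M^n$ be a complete Riemannian manifold, and let $\sigma(k,\Delta,M)\subset[0,\infty)$ be the spectrum of the Hodge Laplacian on square integrable $k$-forms. The most basic invariant of this set is its bottom $\alpha_k$. The vanishing of $\alpha_k$ has a cohomological meaning: all of $\alpha_0,\dots,\alpha_n$ are positive exactly when the unreduced $L^2$ cohomology of $M$ is zero.

Charalambous and Lu \cite{CL1,CL2} showed that if the Ricci curvature of a noncompact $M$ is asymptotically nonnegative, then $\sigma(k,\Delta,M)=[0,\infty)$ for $k\leq q$ and $k\geq n-q$, where $q\geq1$ is a dimension of $M$ at infinity. They also observed that $\alpha_k$ can be positive in the remaining degrees, even on a flat manifold. Over hyperbolic space the pattern is reversed, and $\alpha_k$ vanishes only for $|k-n/2|\leq1/2$ \cite{Don}. In both situations zero belongs to the spectrum in some degree.

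Whether this must always happen is the \emph{zero-in-the-spectrum question}. Gromov \cite{Gr1} raised it for universal covers of closed aspherical manifolds, and Lott \cite{Lott} for all complete manifolds. Farber and Weinberger \cite{FW} found counterexamples to Lott's question among universal covers in dimension at least six; see also Higson, Roe and Schick \cite{HRS}. These manifolds have infinitely generated homology, and the question has since been studied for spaces that are contractible in the following quantitative sense.

\begin{Def}
A metric space is \emph{uniformly contractible} if for every $r$ there is an $R$ such that each ball $B_x(r)$ can be contracted to a point within $B_x(R)$. It is \emph{uniformly $m$-connected} if for every $r$ there is an $R$ such that each map $S^j\to B_x(r)$, $j\leq m$, is null-homotopic in $B_x(R)$.
\end{Def}

A Riemannian manifold has \emph{bounded geometry} if its injectivity radius is positive and its curvature tensor is bounded together with each covariant derivative. Our first result is that no topology is needed to remove zero from the spectrum.

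\begin{thm}\label{thm1}
For every $n\geq7$ there are a complete metric $g$ of bounded geometry on $\R^n$ and a number $\alpha>0$ such that
\[
\sigma(k,\Delta,(\R^n,g))\subset[\alpha,\infty)\qquad\text{for all }0\leq k\leq n.
\]
Moreover, $(\R^n,g)$ is uniformly $(n-5)$-connected.
\end{thm}

We will deduce Theorem \ref{thm1} from the first part of the next result, in which the spaces are uniformly contractible.

\begin{thm}\label{thm2}
(i) There is a uniformly contractible simplicial complex of dimension at most $3$ and of bounded valence whose combinatorial Laplacian on $\ell^2$ chains is invertible in every degree.

(ii) For every $n\geq7$ there is a uniformly contractible Riemannian $n$-manifold with totally geodesic boundary, whose double is complete and has bounded geometry, on which the Hodge Laplacian is invertible in every degree under both the absolute and the relative boundary conditions.
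\end{thm}

The finiteness of the dimension is the main point in (i). In infinite dimensions one can push the $\ell^2$ homology into higher and higher degrees. This happens for an infinite product of free groups, and for the groups of type $F_\infty$ of Sauer and Thumann \cite{ST}; see \cite[Chapter 12]{Luck} for background. To our knowledge no uniformly contractible example of finite dimension was known.

For a uniformly contractible manifold without boundary, the general method for putting zero in the spectrum is index theory. An oriented $M^n$ is \emph{hyperspherical} if for every $\eps>0$ it has an $\eps$-Lipschitz map of nonzero degree to the unit sphere $S^n$ which is constant outside a compact set. The relative index theorem of Gromov and Lawson \cite{GL} shows that some $\alpha_k$ then vanishes \cite{Gr1,Lott}, and Gromov asked whether uniformly contractible manifolds are hyperspherical \cite{Gr1}. Yu proved that some $\alpha_k$ vanishes on a uniformly contractible manifold of bounded geometry if it has finite asymptotic dimension \cite{Yu1}, or more generally if it embeds coarsely in Hilbert space \cite{Yu2}. In the opposite direction, Dranishnikov, Ferry and Weinberger \cite{DFW} constructed uniformly contractible manifolds with no proper Lipschitz map of degree one to Euclidean space. Their examples do not have bounded geometry, and their obstruction is a torsion class. We rule out every nonzero degree, and we do so with bounded geometry.

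\begin{thm}\label{thm3}
For every $n\geq6$ there are a complete uniformly contractible Riemannian manifold $M^n$ of bounded geometry, without boundary, and a number $\eps>0$ such that every $\eps$-Lipschitz map $M\to S^n$ which is constant outside a compact set has degree zero. In particular, every proper Lipschitz map $M\to\R^n$ has degree zero.
\end{thm}

We do not decide whether zero must lie in the spectrum of a uniformly contractible manifold \emph{without boundary}, and our results say nothing about universal covers of closed aspherical manifolds. Theorems \ref{thm2} and \ref{thm3} show that a positive answer to the first of these problems would have to use the absence of boundary, and could not go through hypersphericity.

All three theorems rest on one construction, given in Section \ref{S3}. Starting from a $2$-complex $B$, we replace each triangle by a surface, take a tower of finite covers in which these surfaces become expanders, and form the mapping telescope $T(B)$. Every $\ell^2$ cycle of $B$ bounds in $T(B)$, because it can be spread over the sheets of the covers. Multiplying $B$ by a tree would achieve the same, but would create $\ell^2$ cycles of dimension three. Expansion prevents this. As a result we can replace $T(B)$ by a new $2$-complex with the same $\ell^2$ homology and repeat the process without raising the dimension. This is done in Section \ref{S4}, and in Section \ref{S5} we pass from complexes to manifolds. In Section \ref{S6} we use averages over the fibers of the same covers to contract Lipschitz maps to spheres.

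Several of the ingredients are classical. Replacing cells by aspherical pieces is a simple case of hyperbolization \cite{Gr2}. Expanders entered coarse index theory through Gromov and the work of Higson, Lafforgue and Skandalis \cite{HLS}. Our telescopes are relatives of the warped cones of Roe \cite{Roe}, and expansion along fibers appears in the relative expanders of Arzhantseva and Tessera \cite{AT}. Passing to the boundary of a regular neighborhood by Poincar\'e duality is the device of \cite{FW}.

\section{Bounded Complexes and Uniform Contractibility}\label{S2}

The \emph{valence} of a simplicial complex is the supremum of the number of edges at a vertex. A complex $L$ of finite valence is called \emph{bounded}. We give it the path metric in which all simplices are regular with unit edges. We write $C_k(L)$ for the Hilbert space of square summable real $k$-chains. The boundary operator $\pa$ is bounded, and the combinatorial Laplacian is $\pa\pa^*+\pa^*\pa$.

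Chain maps and chain homotopies are always bounded operators. By the closed range theorem the following are equivalent: the Laplacian is invertible in every degree; $C_*(L)$ is exact; $C_*(L)$ is chain contractible. In this case we say that $L$ is \emph{$\ell^2$-acyclic}.

A simplicial map is \emph{bounded} if the preimages of vertices have bounded cardinality. It then induces a chain map. Subdivisions, collapses and homotopies which follow finitely many local models, with bounded overlap, induce chain maps and chain homotopies whose norms depend only on these models. The same applies to cell complexes with finitely many local models.

Let $\pi:L'\to L$ be a bounded simplicial map. Color the vertices of $L'$ with a bounded number of ordered colors, adjacent vertices receiving different colors. The \emph{mapping cylinder} of $\pi$ is the union of $L$ and the simplices
\[
\{\pi v_0,\dots,\pi v_i,v_i,\dots,v_q\},\qquad 0\leq i\leq q,
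\]
where $v_0<\dots<v_q$ span a simplex of $L'$. Sliding $v$ to $\pi v$, one color at a time, is a strong deformation retraction onto $L$ with tracks of bounded length. It ends in a simplicial retraction which extends $\pi$. Hence the chain complex of the cylinder is homotopy equivalent, relative to $L$ and $L'$, to the algebraic mapping cylinder of $\pi$.

We will use the following criterion twice. Subspaces carry their induced length metrics.

\begin{lem}\label{lemUC}
Let $Y$ be a length space which is a locally finite union of closed connected subspaces $S_0,S_1,\dots$, with $S_s\cap S_t=\emptyset$ for $|s-t|\geq2$. Put $A_t=S_t\cap S_{t+1}$. Assume that $S_0$ is uniformly contractible, and that there are constants $c,C>0$ and a function $R(r)$ such that for all $t\geq1$:
\begin{enumerate}[(a)]
\item $\dist(A_{t-1},A_t)\geq c$, and every ball of radius $c$ in $Y$ contracts within the concentric ball of radius $C$.
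\item There is a strong deformation retraction of $S_t$ onto $A_{t-1}$ in which the track of $x$ has diameter at most $C(1+\dist_{S_t}(x,A_{t-1}))$. The resulting retraction $\rho_t$ multiplies the lengths of curves by at most $C$, and the lengths of curves in $A_t$ by at most $1/2$.
\item If $\dist_{S_t}(x,A_{t-1})\geq R(r)$, then the ball of radius $r$ at $x$ in $S_t$ contracts within the ball of radius $R(r)$.
\end{enumerate}
Then $Y$ is uniformly contractible.
\end{lem}

\begin{proof}
Say that a set has size at most $\ell$ if any two of its points are joined within the set by a curve of length at most $\ell$. Let $E$ be a ball of radius $r$. It has size at most $2r$, and by (a) it meets a number of pieces $S_t$ which is bounded in terms of $r$.

Let $t$ be the least index with $E\subset S_0\cup\dots\cup S_t$. If $E\not\subset S_t$, then the distance in $S_t$ from any point of $E\cap S_t$ to $A_{t-1}$ is at most the size of $E$. The deformation in (b), extended by the identity, therefore moves $E$ a bounded distance, and it multiplies the size by at most $C$. After a bounded number of such steps $E$ lies in a single $S_t$ and has size at most $\ell=\ell(r)$.

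Now either (c) contracts $E$, or $E$ is at bounded distance from $A_{t-1}$ and we deform it into $A_{t-1}\subset S_{t-1}$. We repeat this alternative. From the second application on, each retraction halves the size. After a number of steps bounded in terms of $r$, either $E$ has been contracted, or it lies in $S_0$, or it has size less than $c$. In each case it contracts within a distance which depends only on $r$.
\end{proof}

\section{A Tower of Expanding Covers}\label{S3}

Let $G=SL_2(\Z_5)$, where $\Z_5$ is the ring of $5$-adic integers. For $j\geq1$ let $G_j=SL_2(\Z/5^{j-1}\Z)$ and $d_j=|G_j|$. Thus $d_1=1$ and $120\leq d_{j+1}/d_j\leq125$. The matrices
\[
a=\begin{pmatrix}1&2\\0&1\end{pmatrix},\qquad b=\begin{pmatrix}1&0\\2&1\end{pmatrix}
\]
freely generate a subgroup of finite index in $SL_2(\Z)$ which maps onto every $G_j$. By Selberg's theorem \cite{Sel} (see \cite[Chapter 4]{Lub}) there is a constant $C$ such that for all $j$ and all functions $h$ on $G_j$, with mean $\bar h$,
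\begin{equation}\label{selberg}
\sum_{x\in G_j}|h(x)-\bar h|^2\leq C\sum_{x\in G_j}\left(|h(ax)-h(x)|^2+|h(bx)-h(x)|^2\right).
\end{equation}
The same inequality holds for any pair $zaz^{-1},zbz^{-1}$ with $z\in G$. We call this an \emph{expanding pair}.

Fix a triangulated oriented surface $\Sigma$ of genus two whose boundary is one circle with three edges. For a simplicial complex $B$ of dimension at most two, let $B^h$ be obtained by replacing each triangle with a copy of $\Sigma$. We call these copies the \emph{cells} of $B^h$. Sending the interior vertices of each cell to one of its boundary vertices defines a bounded simplicial map $B^h\to B$. It is the identity on the $1$-skeleton of $B$, and so has degree one on each cell.

We also use an auxiliary metric on $B^h$, in which each cell is a fixed hyperbolic surface with geodesic boundary and the edges of $B$ have length one. At points of the $1$-skeleton of $B$ the links are graphs without loops whose edges have length $\pi$. So this metric is locally CAT$(-1)$ by the link condition \cite[Chapter II.5]{BH}. For the same reason a locally injective simplicial map $B\to K$ induces a local isometry $B^h\to K^h$, provided that the cells are attached compatibly.

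\begin{lem}\label{lemRep}
Let $K$ be a finite connected simplicial $2$-complex. There is an injective homomorphism $\pi_1(K^h)\to G$ under which the image of the fundamental group of every cell contains an expanding pair.
\end{lem}

\begin{proof}
A nonabelian free group satisfies no nontrivial identity with coefficients. Thus a nontrivial word in $a,b$ and two variables $x,y$ is equal to $1$ only on a proper algebraic subset of $SL_2\times SL_2$. It follows that $a,b,x,y$ generate freely for Haar almost every $(x,y)\in G^2$.

The map $(x,y)\mapsto[a,b][x,y]$ sends $(b,a)$ to $1$. It is a submersion there, since the cokernel of its differential is dual to the common centralizer of $a$ and $b$ in $\mathfrak{sl}_2$, which is zero. By the implicit function theorem and Fubini's theorem, $G$ has an open subgroup $G'$ such that almost every $w\in G'$ can be written as
\begin{equation}\label{word}
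w=[a,b][x,y],\qquad\text{where $a,b,x,y$ generate freely.}
\end{equation}

Label the edges of $K$ by independent Haar distributed elements of $G'$. Almost surely, holonomy embeds the fundamental group of the $1$-skeleton in $G$. The holonomy around each triangle is Haar distributed in $G'$, so almost surely it has trace different from $\pm2$ and is of the form \eqref{word}. Fix such a labeling.

We now attach the cells one at a time, using the transcendental conjugation argument of Shalen \cite{Sha}. Suppose that the fundamental group $L$ of the complex built so far is embedded in $G$, and let $w\in L$ be the boundary of the next cell. By \eqref{word}, $\pi_1(\Sigma)$ embeds as a subgroup $S\subset G$ which contains $a,b$ and has boundary element $w$. We must embed $L*_{\langle w\rangle}S$.

Both $L$ and $S$ are fundamental groups of compact locally CAT$(-1)$ spaces in which $w$ is a simple closed geodesic. So their solvable subgroups are cyclic, and $\langle w\rangle$ is maximal cyclic and malnormal in each of them. Diagonalize $w$ over an algebraic closure of $\mathbb Q_5$. If an element $g$ of $L$ or $S$ has a zero entry in this basis, then $w$ and $gwg^{-1}$ have a common eigenvector. They therefore generate a solvable group, and $g\in\langle w\rangle$.

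The closure of $\langle w\rangle$ in $G$ is uncountable. So it contains an element $z=\operatorname{diag}(\mu,\mu^{-1})$ with $\mu$ transcendental over the field generated by the entries of $L$ and $S$. For $g_i\in L\setminus\langle w\rangle$ and $s_i\in S\setminus\langle w\rangle$, the product
\[
g_1(zs_1z^{-1})\cdots g_l(zs_lz^{-1})
\]
is a Laurent polynomial in $\mu$. The coefficient of $\mu^{2l}$ is
\[
\prod_{i=1}^l(s_i)_{12}\prod_{i=2}^l(g_i)_{21}\cdot g_1\begin{pmatrix}0&1\\0&0\end{pmatrix}\neq0,
\]
so the product is not $1$. Every element of the amalgam is conjugate to such a word or to an element of a factor. Hence $L$ and $zSz^{-1}$ generate a copy of $L*_{\langle w\rangle}S$.
\end{proof}

Let $B$ be a connected complex of dimension at most two and valence at most $v$. Color its vertices with $v^2+1$ colors so that distinct vertices joined by at most two edges have different colors. This gives a locally injective simplicial map from $B$ to the $2$-skeleton $K$ of a $v^2$-simplex. We fix the homomorphism of Lemma \ref{lemRep} for this $K$. Its reductions define $G_j$-covers of $K^h$, and we let $B_j$ be their pullbacks to $B^h$. We obtain a tower
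\[
B=B_0\xleftarrow{\ \pi_1\ }B_1=B^h\xleftarrow{\ \pi_2\ }B_2\xleftarrow{\ \pi_3\ }\cdots.
\]

\begin{Def}
The \emph{telescope} $T(B)$ is the union of the mapping cylinders of the maps $\pi_j$. For a vertex $u$ of $B$ and $j\geq1$, we denote by $F_j(u)\subset B_j$ the fiber of the cover $B_j\to B_1$ over $u$.
\end{Def}

The telescope has dimension at most three, and its valence is bounded in terms of $v$. It deformation retracts onto $B$, with tracks of length at most $C(1+\dist(\cdot,B))$, and the retraction $T(B)\to B$ is simplicial.

\begin{prop}\label{propT}
There are a constant $C$ and a function $R(r)$, depending only on $v$, with the following properties.
\begin{enumerate}[(i)]
\item The inclusion $C_*(B)\to C_*(T(B))$ is null-homotopic, by a homotopy of norm at most $C$.
\item $\|c\|\leq C\|\pa c\|$ for every $c\in C_3(T(B))$.
\item If $\dist(x,B)\geq R(r)$, then the ball of radius $r$ at $x$ in $T(B)$ contracts within the ball of radius $R(r)$.
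\item Let $h$ be an $\eta$-Lipschitz map from $T(B)$ to a Euclidean space, and let $h_j(u)$ be its mean over $F_j(u)$. For adjacent vertices $u,u'$ of $B$,
\[
|h_j(u)-h_j(u')|+|h_j(u)-h_{j+1}(u)|\leq C\eta.
\]
If $u$ belongs to a triangle, then $|h_j(u)-h(x)|\leq C\eta$ for some $x\in F_j(u)$.
\end{enumerate}
\end{prop}

\begin{proof}
For (i) and (ii) we may use the algebraic telescope, since (ii) is preserved by homotopy equivalences of complexes that vanish above degree three. This is the Hilbert sum of the $C_*(B_j)$, $j\geq0$, and of shifted copies $s_jC_*(B_j)$, $j\geq1$, with
\[
\pa(s_jc)=c-\pi_jc-s_j\pa c.
\]
Let $p_j=\pi_1\cdots\pi_j$. Let $\tau_1:C_*(B)\to C_*(B_1)$ fix vertices and edges and send each triangle to the fundamental chain of its cell. Let $\tau_jc$ be the full lift of $\tau_1c$ to $B_j$, divided by $d_j$. Put $p_0=\tau_0=1$ and $d_0=1$. These are chain maps, and
\begin{equation}\label{transfer}
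\pi_j\tau_j=\tau_{j-1},\qquad\|\tau_j\|\leq Cd_j^{-1/2},\qquad\|p_j\|\leq Cd_j^{1/2}.
\end{equation}

(i) The series $D=-\sum_{j\geq1}s_j\tau_j$ converges in norm, and
\[
\pa D+D\pa=\sum_{j\geq1}(\tau_{j-1}-\tau_j)=\tau_0.
\]

(ii) Write $c=\sum_{j\geq1}s_jc_j$ with $c_j\in C_2(B_j)$. Put $c_0=0$ and $e_j=c_j-\pi_{j+1}c_{j+1}$. Then
\[
\|\pa c\|^2=\sum_{j\geq1}\|\pa c_j\|^2+\sum_{j\geq0}\|e_j\|^2.
\]
The preimage in $B_j$ of a cell is an oriented surface. On it $c_j$ is a function on the triangles, and the coefficients of $\pa c_j$ on interior edges are the differences of this function across those edges. The cell contains two loops of bounded length whose holonomies form an expanding pair. By \eqref{selberg}, the dual graph of its preimage satisfies a Poincar\'e inequality with a constant independent of $j$. Summing over the cells, we find that $c_j$ is within $C\|\pa c_j\|$ of a chain which is constant over each cell, that is, of the image of $\tau_j$. By \eqref{transfer}, $\tau_jp_j$ is a uniformly bounded projection onto this image. Therefore
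\begin{equation}\label{est1}
\|c_j-\tau_jp_jc_j\|\leq C\|\pa c_j\|.
\end{equation}
On the other hand $p_jc_j=-\sum_{i<j}p_ie_i$, so that
\begin{equation}\label{est2}
\|\tau_jp_jc_j\|\leq C\sum_{i<j}(d_i/d_j)^{1/2}\|e_i\|\leq C\sum_{i<j}10^{\,i-j}\|e_i\|.
\end{equation}
Squaring \eqref{est1} and \eqref{est2} and summing over $j$ gives (ii).

(iii) The compact space $K^h$ has finitely many closed geodesics of length at most $\ell$. By injectivity in Lemma \ref{lemRep}, none of them has trivial holonomy in $G_j$ once $j\geq j(\ell)$. Since $B^h\to K^h$ is a local isometry, $B_j$ then has no closed geodesic of length at most $\ell$, and its balls of radius $\ell/4$ in the auxiliary metric are contractible. A ball of radius $r$ in $T(B)$ can be pushed down a distance at most $C(1+r)$ into a ball of radius $C(1+r)$ in a single level $B_j$. If it is far enough from $B$, it contracts there.

(iv) The lifts of the edge $uu'$ match $F_j(u)$ with $F_j(u')$. The edges $\{x,\pi_{j+1}x\}$ join $F_{j+1}(u)$ to $F_j(u)$ with constant multiplicity. This gives the first estimate. If $u$ lies in a cell, then there are loops of bounded length at $u$ whose holonomies form an expanding pair. By \eqref{selberg} the mean of $|h-h_j(u)|^2$ over $F_j(u)$ is at most $C\eta^2$, which gives the second estimate.
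\end{proof}

\section{A Complex Without Zero in Its Spectrum}\label{S4}

In this section we prove Theorem \ref{thm2}(i). The next lemma brings the dimension of a telescope back to two. It also brings the valence back to an absolute constant, so that the estimates do not deteriorate when we iterate.

\begin{lem}\label{lemFold}
There is an absolute constant $v_0$ with the following property. Let $T$ be a connected complex of dimension at most three and valence at most $v$, such that $\|c\|\leq C_0\|\pa c\|$ on $C_3(T)$. Then there are a connected complex $B$ of dimension at most two and a bounded simplicial map $f:B\to T$ such that:
\begin{enumerate}[(i)]
\item $f:C_*(B)\to C_*(T)$ is a chain homotopy equivalence. The multiplicity of $f$, and the norms of a homotopy inverse and of the homotopies, are bounded in terms of $v$ and $C_0$.
\item $B$ and all its edgewise subdivisions have valence at most $v_0$.
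\end{enumerate}
\end{lem}

Here the edgewise subdivision of order $\lambda$ cuts each edge into $\lambda$ equal edges and each triangle into $\lambda^2$ equal triangles.

\begin{proof}
We first construct a cell complex $B'$. To the $1$-skeleton of $T$ add a loop $\gamma_\tau$ at one vertex of each $3$-simplex $\tau$. For each triangle $\sigma$ attach a disc along the following closed path. It runs around $\pa\sigma$ and then, for every $\tau\supset\sigma$, goes to $\gamma_\tau$ along at most one edge of $\tau$, runs around $\gamma_\tau$ with the sign of the incidence number $[\tau:\sigma]$, and returns. Collapsing the loops gives a map $f':B'\to T$ which sends this disc onto $\sigma$ with degree one. We have
\[
C_2(B')=C_2(T),\qquad C_1(B')=C_1(T)\oplus C_3(T),\qquad C_0(B')=C_0(T),
\]
and the boundary map $C_2(B')\to C_1(B')$ is $(\pa_2,\pa_3^*)$.

By assumption $\im\pa_3$ is closed, so $C_2(T)=\ker\pa_3^*\oplus\im\pa_3$. Let $D_*$ be the complex $\ker\pa_3^*\to C_1(T)\to C_0(T)$. Then
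\begin{align*}
C_*(T)&=D_*\oplus\bigl(C_3(T)\xrightarrow{\ \pa_3\ }\im\pa_3\bigr),\\
C_*(B')&=D_*\oplus\bigl(\im\pa_3\xrightarrow{\ \pa_3^*\ }C_3(T)\bigr).
\end{align*}
Both arrows are isomorphisms with inverse of norm at most $C_0$, and $f'$ is the identity on $D_*$. So $f'$ is a chain homotopy equivalence, with the required bounds.

We now reduce the valence. Replace each vertex of the $1$-skeleton of $B'$ by a finite tree, and subdivide, to obtain a simplicial graph $\Gamma$ of valence at most three. The attaching paths lift to closed edge paths in $\Gamma$ whose lengths and overlaps are bounded in terms of $v$. For a suitable $m=m(v)$ we can assign to each path an interval of integers in $[0,m]$, longer than the path, so that paths which meet receive disjoint intervals. Lift each path to $\Gamma\times[0,m]$ as follows: start at the bottom of its interval, go up one unit after each edge, and at the end descend vertically to the starting point. Altogether the lifted paths visit each vertex of $\Gamma\times[0,m]$ at most twice.

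Triangulate the squares of $\Gamma\times[0,m]$. Along each lifted path attach a triangulated annulus with new inner vertices, and fill it with a disc triangulated in a zigzag. The resulting complex has valence bounded by an absolute constant. It maps to $B'$ by collapsing the intervals $[0,m]$ and the trees, and this map is a chain homotopy equivalence with bounds depending on $v$. Let $B$ be an edgewise subdivision of it, of order depending on $v$, on which the composite map to $T$ has a simplicial approximation $f$. Then (i) holds. Edgewise subdivision of any order takes a $2$-complex of valence $v'$ to one of valence at most $\max(6,2v'+2)$, which gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}(i)]
We define complexes $B^t$ of valence at most $v_0$ and dimension at most two, and put $T^t=T(B^t)$. Let $B^0$ be a point, so that $T^0$ is a tree. Given $B^{t-1}$, Proposition \ref{propT}(ii) allows us to apply Lemma \ref{lemFold} to $T^{t-1}$, with absolute constants. Let $f_t:\hat B^t\to T^{t-1}$ be the resulting map, and let $B^t$ be the edgewise subdivision of $\hat B^t$ of order $\lambda$. In the metric of $B^t$ the map $f_t$ is $C/\lambda$-Lipschitz, with $C$ absolute. We fix $\lambda$, independently of $t$, so large that the composite
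\begin{equation}\label{half}
T^t\longrightarrow B^t\xrightarrow{\ f_t\ }T^{t-1}
\end{equation}
is $1/2$-Lipschitz.

Let $S_0=T^0$. For $t\geq1$ let $S_t$ be the union of three complexes: the mapping cylinder of $f_t$; a copy of $\hat B^t\times[0,1]$, triangulated by a fixed rule so that its ends are $\hat B^t$ and $B^t$; and the telescope $T^t$. Let
\[
X=\bigcup_{t\geq0}S_t,\qquad S_t\cap S_{t+1}=T^t.
\]
Thus $X$ is the union of the mapping cylinders in the diagram
\[
T^0\xleftarrow{\ f_1\ }B^1\xrightarrow{\ \iota_1\ }T^1\xleftarrow{\ f_2\ }B^2\xrightarrow{\ \iota_2\ }T^2\xleftarrow{\ f_3\ }\cdots,
\]
where the $\iota_t$ are the inclusions. All bounds are independent of $t$, so $X$ is a bounded complex of dimension at most three.

The pieces $S_t$ satisfy the assumptions of Lemma \ref{lemUC}, with $A_t=T^t$. Condition (a) holds because $X$ is bounded and the product cylinders separate $T^{t-1}$ from $T^t$. Condition (b) follows from \eqref{half}, and (c) from Proposition \ref{propT}(iii). So $X$ is uniformly contractible.

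Finally, $C_*(X)$ is homotopy equivalent to the mapping cone of
\[
f-\iota:\ \bigoplus_{t\geq1}C_*(B^t)\longrightarrow\bigoplus_{t\geq0}C_*(T^t),
\]
where the sums are Hilbert sums, $f=\bigoplus f_t$ and $\iota=\bigoplus\iota_t$. Since the bounds are uniform, $f$ is a homotopy equivalence by Lemma \ref{lemFold}, and $\iota$ is null-homotopic by Proposition \ref{propT}(i). Therefore $f-\iota$ is a homotopy equivalence, its cone is contractible, and $X$ is $\ell^2$-acyclic.
\end{proof}

\section{The Laplacian on $k$-Forms over $\R^n$}\label{S5}

To pass to manifolds we need smooth regular neighborhoods with uniform bounds. An \emph{immersed polyhedron} is a connected bounded complex $Z$ with a locally injective map $\phi:Z\to\R^n$ which is affine on simplices. We give it the length metric pulled back by $\phi$. A family of immersed polyhedra has \emph{finite type} if the valences are uniformly bounded and only finitely many images of simplices occur, up to translation by $\Z^n$.

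\begin{lem}\label{lemThick}
Let $Z$ belong to a family of finite type. Then $Z$ is a closed subpolyhedron of a flat $n$-manifold $U$, to which $\phi$ extends as a local isometry. There is a smooth function $\beta:U\to[0,1]$, greater than $3/4$ on $Z$, such that $N(Z)=\{\beta\geq1/2\}$ is complete and has the following properties, with constants depending only on the family.
\begin{enumerate}[(i)]
\item All derivatives of $\beta$ are bounded, $|\n\beta|\geq c$ on $\{1/2\leq\beta\leq3/4\}$, and every point of $N(Z)$ is the center of a Euclidean ball of radius $c$ in $U$.
\item $N(Z)$ is bi-Lipschitz homeomorphic, relative to $Z$, to a regular neighborhood of $Z$ which is a polyhedron of finite type.
\item $N(Z)\setminus Z$ is foliated by segments of bounded length running from $\pa N(Z)$ to $Z$. They identify it with $\pa N(Z)\times[0,1)$ and define a Lipschitz deformation retraction onto $Z$.
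\end{enumerate}
\end{lem}

\begin{proof}
There are finitely many local models. So there are $r_0,c>0$ such that $|\phi(x)-\phi(y)|\geq c\,d(x,y)$ whenever $d(x,y)\leq2r_0$. Choose $\eta\ll cr_0$. For each $x\in Z$ take the Euclidean ball of radius $\eta$ at $\phi(x)$, and glue the balls of $x$ and $y$ along their intersection whenever $d(x,y)\leq r_0$. If this intersection is nonempty, then $d(x,y)\leq2\eta/c\ll r_0$. So the gluing relation is transitive, and the result is a Hausdorff flat manifold $U$.

Choose a $\Z^n$-periodic triangulation of $\R^n$, of mesh much smaller than $\eta$, in which the images of all simplices of the family are subcomplexes. Pull it back to a neighborhood of $Z$ in $U$ and subdivide barycentrically, so that $Z$ is a full subcomplex. Let $\beta_0$ be the piecewise linear function which is $1$ at the vertices of $Z$ and $0$ at all other vertices. Then $\{\beta_0\geq1/2\}$ is a regular neighborhood of $Z$ \cite[Chapter 3]{RS}.

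Every point with $0<\beta_0<1$ has a unique expression $\beta_0z+(1-\beta_0)y$ in its simplex, with $z\in Z$ and $\beta_0(y)=0$. The segments $[y,z]$ give (iii) for this neighborhood. The vector field $V=z-y$ is uniformly Lipschitz on $\{1/8\leq\beta_0\leq7/8\}$, and $d\beta_0(V)=1$. Let $\beta$ be the convolution of $\beta_0$ with a smooth kernel of small fixed radius. Then $\beta$ is uniformly close to $\beta_0$, and $d\beta(V)\geq1/2$ on $\{1/4\leq\beta_0\leq13/16\}$. This gives (i), and sliding along the segments gives (ii) and (iii).
\end{proof}

We use two standard facts. First, if a complete manifold of bounded geometry is bi-Lipschitz homeomorphic to a bounded complex, then its unreduced $L^2$ cohomology is isomorphic to the $\ell^2$ cohomology of the complex \cite{Dod,GKS}. Second, the unreduced $L^2$ cohomology of a complete manifold vanishes in all degrees if, and only if, zero is not in $\sigma(k,\Delta)$ for any $k$ \cite{Lott}.

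\begin{proof}[Proof of Theorem \ref{thm1} and Theorem \ref{thm2}(ii)]
Let $X$ be the complex of Section \ref{S4}. Color its vertices with finitely many colors so that distinct vertices joined by at most two edges have different colors. Send the colors to points in general position in $\R^{n-1}$. Two simplices with a common vertex have at most seven vertices together, and $n-1\geq6$. So we get an immersed polyhedron of finite type $X\to\R^{n-1}\subset\R^n$. Let $N=N(X)$ be its $n$-dimensional neighborhood. By Lemma \ref{lemThick}(i) we can change the metric in a collar, within its bi-Lipschitz class and with bounds on all derivatives, so that it is a product near $\pa N$. Then
\[
M=N\cup\bigl(\pa N\times[0,\infty)\bigr)
\]
and the double of $N$ are complete and have bounded geometry. We triangulate them using Lemma \ref{lemThick}(ii).

\emph{The spectrum.} The neighborhood $N$ collapses to $X$ according to finitely many local models. So it is uniformly contractible and $\ell^2$-acyclic. In particular it is orientable. The dual cell decomposition gives a homotopy equivalence between $C_*(N,\pa N)$ and the Hilbert dual of $C_{n-*}(N)$, so $C_*(N,\pa N)$ is exact. By the long exact sequence $\pa N$ is $\ell^2$-acyclic. The chain complex of $\pa N\times[0,\infty)$ is a tensor product with $C_*(\pa N)$, and is contractible as well. By the Mayer--Vietoris sequence, $M$ and the double of $N$ are $\ell^2$-acyclic. So their Laplacians are invertible in every degree. The absolute and relative Laplacians of $N$ are the restrictions of the Laplacian of the double to the even and the odd forms. This proves Theorem \ref{thm2}(ii).

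\emph{The diffeomorphism type.} $M$ is diffeomorphic to the interior of $N$. Let $N'$ be the $(n-1)$-dimensional neighborhood of $X$. By the uniqueness of regular neighborhoods, $N$ is homeomorphic to $N'\times[0,1]$. So $M$ is homeomorphic to the product of $\R$ with a contractible open manifold, and is contractible and simply connected at infinity. By Stallings' theorem \cite{Sta}, a smooth manifold of dimension at least five with these two properties is diffeomorphic to $\R^n$.

\emph{Uniform connectivity.} Let $S^j\to B_x(r)\subset M$ be a map, with $j\leq n-5$. If the ball meets $N$, we push the map into $N$ and contract it there. Otherwise we push it into the slice $\pa N\times\{s\}$ through $x$, and regard it as a map into $\pa N$. It extends to a disc $D^{j+1}\to N$ of diameter bounded in terms of $r$. Since $(j+1)+3<n$, general position moves the disc off $X$, and Lemma \ref{lemThick}(iii) pushes it into $\pa N$. Its image is connected and meets a bounded number of simplices, so it has bounded diameter in the slice.
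\end{proof}

\begin{remark}
The vanishing of $L^2$ cohomology is a bi-Lipschitz invariant. So zero stays out of the spectrum for every metric uniformly equivalent to $g$, and in particular under the continuous deformations studied in \cite{CL1}.
\end{remark}

\section{Uniformly Contractible Manifolds That Are Not Hyperspherical}\label{S6}

It remains to prove Theorem \ref{thm3}. One can build a model of hyperbolic space from a ball by repeatedly adding a collar and rescaling. We follow this process, but before each rescaling we attach a telescope to the boundary and thicken it. Let $n\geq6$. All constants in this section depend only on $n$.

Fix a small $\eps_0=\eps_0(n)$. A complete connected flat $n$-manifold $W$, with smooth connected boundary and a local isometry $\phi:W\to\R^n$, is \emph{admissible} if the second fundamental form of $\pa W$ has norm at most $\eps_0$. We extend $W$ along its outer normals by a flat collar of width $1/(2\eps_0)$, and denote by $\delta$ the distance from $W$. On the collar $|\n^2\delta|\leq2\eps_0$. Every point with $\delta<1/(4\eps_0)$ is the center of a Euclidean ball of radius $1/(4\eps_0)$.

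Pull back the standard triangulation of $\R^n$ with vertex set $\Z^n$ to this region. Let $\delta'$ be the piecewise linear function whose values at the vertices are those of $\delta$ rounded to $\eps_0\Z$, and put
\[
P=\{\delta'\leq10\sqrt n\}.
\]
Near $\pa P$ we have $|\n\delta'-\n\delta|\leq C\eps_0$. Thus $\pa P$ is a Lipschitz graph over $\pa W$, and $P$ is the union of $W$ with a collar foliated by normal segments. We triangulate $P$ by subdividing its convex cells barycentrically. Let $B$ be the $2$-skeleton of $\pa P$, and let
\[
Z=P\cup_BT(B).
\]

\begin{lem}\label{lemImm}
The map $\phi$ extends from $P$ to $Z$ so that the polyhedra $Z$ obtained from all admissible $W$ form a family of immersed polyhedra of finite type.
\end{lem}

\begin{proof}
For a vertex $u$ of $B$ let $\nu(u)\in\R^n$ be $\n\delta(u)$ rounded to $\eps_0\Z^n$. Color the vertices of $T(B)\setminus B$ with a bounded number of colors, so that distinct vertices joined by at most two edges of $T(B)$ have different colors. If such a vertex $w$ has color $i$ and retracts to $u\in B$, put
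\[
\phi(w)=\phi(u)+\nu(u)+\xi_i,\qquad|\xi_i|\leq\eps_0,
\]
and extend affinely. Only finitely many local configurations occur up to $\Z^n$. We choose the vectors $\xi_i$ generically with respect to all of them.

Two simplices of $T(B)$ with a common vertex have at most $7\leq n+1$ vertices together. Those outside $B$ have images which are affinely independent modulo the affine span of the images of those in $B$. So if two points of these simplices have the same image, their barycentric coordinates outside $B$ agree, and their components in $B$ have the same image. These components lie in a common Euclidean ball of the collar, so they agree too. Thus $\phi$ is locally injective on $T(B)$.

Finally, let $x\in T(B)\setminus B$ be close to $B$, and let $y\in B$ be its retraction. Then $\phi(x)=\phi(y)+s(\n\delta(y)+O(\eps_0))$ for some small $s>0$. The function $\delta'$ increases in this direction, so $x$ is mapped to the outer side of $\pa P$. Hence $\phi$ is locally injective on $Z$.
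\end{proof}

Let $W'=N(Z)$, and let $S$ be the closure of $W'\setminus W$. We deform $S$ onto $\pa W$ in three steps: along the segments of Lemma \ref{lemThick}, then from $T(B)$ to $B$, and then along the normal segments. The resulting retraction multiplies lengths by at most a constant $C_1$. We also need to compare $S$ with its outer boundary.

\begin{lem}\label{lemOut}
There is a map $q:S\to\pa W'$, not necessarily continuous, which is the identity on $\pa W'$ and satisfies
\[
d_S(x,q(x))\leq C,\qquad d_{\pa W'}(q(x),q(y))\leq C\,(1+d_S(x,y)).
\]
In particular $\pa W'$ is connected.
\end{lem}

\begin{proof}
We use the triangulation of $U$ from Lemma \ref{lemThick}, and identify $\pa W'$ with $\{\beta_0=1/2\}$. The frontier of $Z$ in $U$ is $Z^\circ=\pa P\cup T(B)$. The two families of segments give a Lipschitz map $S\to Z^\circ$ which moves points a bounded distance.

Near a point of $Z^\circ$, the set $U\setminus Z$ is obtained from a ball, or from the region above a Lipschitz graph, by removing a polyhedron of codimension at least three. Hence for each vertex $z$ of $Z^\circ$ the open star of $z$, with $Z$ removed, is nonempty and connected. It retracts along the segments onto its intersection $O_z$ with $\pa W'$. So $O_z$ is connected, and by finite type it has bounded diameter in $\pa W'$. If $zz'$ is an edge of $Z^\circ$, then $O_z$ meets $O_{z'}$. We let $q(x)$ be a point of $O_z$, where $z$ is a vertex of the smallest simplex containing the image of $x$ in $Z^\circ$. For $x\in\pa W'$ we can take $q(x)=x$.
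\end{proof}

By Lemma \ref{lemThick}(i) there is a $\lambda=\lambda(n)\geq2C_1$ such that $W'$ becomes admissible when its lengths are multiplied by $\lambda$. Let $W_0$ be a Euclidean ball of radius $1/\eps_0$. Given $W_t$, we apply the construction to $(W_t,\lambda^t\phi)$ and call the result $W_{t+1}$. We write $P_t$, $B^t$ and $T^t=T(B^t)$ for the objects that occur in this step. Put
\[
M=\bigcup_{t\geq0}W_t,\qquad S_0=W_0,\qquad S_t=\overline{W_t\setminus W_{t-1}},\qquad A_t=\pa W_t.
\]
Then $M$ is a smooth manifold without boundary, with an immersion $\phi:M\to\R^n$. Fix a smooth function $\chi:\R\to[0,1]$ which is $1$ near $1/2$ and $0$ on $[3/4,1]$. We give $M$ the metric
\[
g=\lambda^{2\kappa}\phi^*g_E,\qquad\kappa=0\ \text{on }S_0,\qquad\kappa=t-1+\chi(\beta)\ \text{on }S_t,
\]
where $g_E$ is the Euclidean metric and $\beta$ is the function which defines $W_t$. From now on lengths are measured in $g$.

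\begin{lem}
$(M,g)$ is complete, has bounded geometry, and is uniformly contractible.
\end{lem}

\begin{proof}
The function $\kappa$ is smooth, and equals $t$ near $A_t$. In the flat metric $\lambda^{2t}\phi^*g_E$, every point of $S_t$ is the center of a Euclidean ball of fixed radius on which $\kappa-t$ and all its derivatives are uniformly bounded. So $g$ is complete and has bounded geometry.

We apply Lemma \ref{lemUC}. Condition (a) holds because of the collars $P_t\setminus W_t$ and the bound on the injectivity radius. The deformation described before Lemma \ref{lemOut} gives (b), since it multiplies the $g$-length of a curve in $A_t$ by at most $C_1/\lambda\leq1/2$. A ball in $S_t$ which is far from $A_{t-1}$ deforms along the segments into a ball in $T^{t-1}$ which is far from $B^{t-1}$. So (c) follows from Proposition \ref{propT}(iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
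Let $L_t=\overline{P_t\setminus W_t}$ be the collar outside $W_t$, and put $\Omega_t=S_t\cup L_t$. Note that
\begin{equation}\label{incl}
L_t\cup T^t\subset S_{t+1}\subset\Omega_{t+1}.
\end{equation}
The normal segments identify $A_t$ with $\pa P_t$ by a bi-Lipschitz map. By Lemma \ref{lemOut} we can therefore assign to each $x\in\Omega_t$ a vertex $u(x)$ of $B^t$, at bounded distance from $x$ in $\Omega_t$, such that
\begin{equation}\label{coarse}
d_{B^t}(u(x),u(y))\leq C\,(1+d_{\Omega_t}(x,y)).
\end{equation}
For $t=0$ this is clear from compactness. For $x\in L_t$ we take $u(x)$ at bounded distance from $x$ in $L_t$. Let $\{\psi_y\}$ be a uniformly Lipschitz partition of unity on $\Omega_t$, of bounded multiplicity, subordinate to the unit balls of $\Omega_t$ centered at the points $y$ of a net.

For a map $h:\Omega_t\cup T^t\to\R^{n+1}$ we define maps $\Av^t_sh$ on $\Omega_t$, for $s\geq0$. In the notation of Proposition \ref{propT}(iv), let
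\[
\Av^t_0h=h,\qquad\Av^t_jh(x)=\sum_y\psi_y(x)\,h_j(u(y))\quad(j=1,2,\dots),
\]
and interpolate linearly between consecutive integers.

Call $h$ \emph{$\eta$-good} if it is $\eta$-Lipschitz along curves and $\bigl||h|-1\bigr|\leq\eta$. Every vertex of $B^t$ lies in a triangle. So, by Proposition \ref{propT}(iv) and \eqref{coarse}, the values which enter $\Av^t_sh$ near a given point differ from each other by at most $C\eta$, and they are within $C\eta$ of a value of $h$. It follows that
\begin{equation}\label{good}
h\text{ is $\eta$-good}\quad\Longrightarrow\quad\Av^t_sh\text{ is $C\eta$-good},
\end{equation}
with $C$ independent of $s$ and $t$. If $h$ is given and $\eta$-good only on $L_t\cup T^t$, then $\Av_s^th$ is still defined on $L_t$, and \eqref{good} holds there.

Let $F:M\to S^n\subset\R^{n+1}$ be $\eps$-Lipschitz, and equal to a constant $e$ outside a compact set. Choose continuous functions $\theta,\theta':L_t\to[0,1]$ with $\max(\theta,\theta')=1$, such that $(\theta,\theta')=(1,0)$ on $A_t$ and $(\theta,\theta')=(0,1)$ on $\pa P_t$. With $L_{-1}=\emptyset$, define
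\[
F_s(x)=\begin{cases}\Av^t_sF(x),&x\in S_t\setminus L_{t-1},\\[0.3em]
\Av^t_{s\theta(x)}\bigl(\Av^{t+1}_{s\theta'(x)}F\bigr)(x),&x\in L_t.\end{cases}
\]
The second expression makes sense by \eqref{incl}. It equals $\Av_s^tF$ on $A_t$ and $\Av_s^{t+1}F$ on $\pa P_t$. So $F_s(x)$ is continuous on $M\times[0,\infty)$, and $F_0=F$. At most two averages are taken at any point, so \eqref{good} gives
\[
\bigl||F_s|-1\bigr|\leq C^2\eps\qquad\text{for all }s\geq0.
\]
We fix $\eps$ with $C^2\eps<1$.

The vertices of all the telescopes $T^t$ form a closed discrete subset of $M$. Hence only finitely many of the fibers over which we average meet a given compact set. It follows that all the maps $\Av^t_sF$ equal $e$ outside one compact set, and are identically $e$ for $s\geq s_0$, where $s_0$ does not depend on $t$. We apply this observation once more, to this larger compact set, and use $\max(\theta,\theta')=1$. We find that the maps $F_s$ equal $e$ outside a compact set independent of $s$, and that $F_s\equiv e$ for large $s$. Thus $F_s/|F_s|$ is a compactly supported homotopy from $F$ to a constant map, and $\deg F=0$.

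A proper Lipschitz map $M\to\R^n$ of nonzero degree would contradict this, after composition with a dilation by a small factor and a compactly supported map $\R^n\to S^n$ of degree one.
\end{proof}

\end{document}
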